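\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal E}
\newcommand{\calX}{\mathcal X}
\newcommand{\calK}{\mathcal K}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Controllability with nonlinear boundary conditions]{Small-time global controllability of the heat equation with arbitrary nonlinear boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the internally controlled heat equation with boundary condition $\partial_\nu y+f(y)=0$ is globally exactly controllable to trajectories, in arbitrarily small time, for every locally Lipschitz function $f$. No sign or growth condition is imposed, whereas the previously known result requires $f(s)=o(|s|\log^{1/2}|s|)$. We also treat all monotone boundary laws, including Signorini's condition, with a cost that does not depend on the law. Both results follow from a quantitative rapid stabilization whose overshoot on the boundary is bounded by an absolute constant.
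\end{abstract}
\maketitle

\section{Introduction}
Throughout, $\Omega\subset\R^n$, $n\geq1$, is a bounded connected open set of class $C^2$ with outward normal $\nu$, and the control acts on an arbitrary nonempty open set $\omega\subset\Omega$. We write $Q_T:=(0,T)\times\Omega$ and $\Sigma_T:=(0,T)\times\partial\Omega$, and we study the system
\begin{equation}\label{sys}
\begin{cases}
y_t-\Delta y+F(y,\nabla y)=1_\omega u&\text{in }Q_T,\\
\partial_\nu y+f(y)=0&\text{on }\Sigma_T,\\
y(0)=y_0&\text{in }\Omega.
\end{cases}
\end{equation}
Our subject is the boundary nonlinearity $f:\R\to\R$, and the main case is already $F=0$. The interior nonlinearity may be slightly superlinear, as in \cite{FGGP2}: we assume that, for every $K>0$,
\begin{equation}\label{hypF}
\begin{gathered}
F\text{ is Lipschitz on }[-K,K]\times\R^n,\\
\lim_{|s'|\to\infty}\ \sup_{|s|\leq K,\ p\in\R^n}\frac{|F(s+s',p)-F(s,p)|}{|s'|\log^{3/2}|s'|}=0 .
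\end{gathered}
\end{equation}
A \emph{trajectory} is a bounded solution $\bar y$ on $[0,T]$ with $u=0$. The system is \emph{globally controllable to trajectories in time $T$} if, for every trajectory $\bar y$ and every $y_0\in L^\infty(\Omega)$, some control produces a bounded solution with $y(T)=\bar y(T)$.

Two standard examples are the radiation law $f(s)=|s|^3s$ and the boundary reaction $f(s)=-|s|^{q-1}s$, $q>1$. In the second one, with $F=0$, every positive uncontrolled solution blows up in finite time \cite{HY}.\\

For interior nonlinearities, global controllability requires a growth restriction. It holds for growth $o(|s|\log^{3/2}|s|)$ by Fern\'andez-Cara--Zuazua \cite{FZ} (see also Barbu \cite{Ba}), and it fails for some nonlinearities of size $|s|\log^q|s|$ with $q>2$ \cite{FZ}. Even dissipative powers prevent it in small time \cite{AT}. Results in large time for intermediate growth are given in \cite{LB}.

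The corresponding problem for boundary nonlinearities was studied by Doubova, Fern\'andez-Cara and Gonz\'alez-Burgos \cite{DFG}. They obtained approximate controllability for globally Lipschitz $f$ and, under further assumptions, null controllability for small data or in large time. Fern\'andez-Cara, Gonz\'alez-Burgos, Guerrero and Puel then controlled the linear equation with $\partial_\nu y+b(t,x)y=0$ at a cost of order $\exp(C\|b\|_\infty^2)$ \cite{FGGP1}. From this they deduced global controllability to trajectories of \eqref{sys} when $f(s)=o(|s|\log^{1/2}|s|)$ at infinity \cite{FGGP2}. As far as we know this is still the best global result in small time; the recent paper \cite{Vi} concerns linear Fourier conditions. In particular, the question was open for both examples above, and also for unilateral conditions such as Signorini's.\\

Our approach comes from the work of Xiang on the heat and Navier--Stokes equations \cite{X1,X2}. There, a high-gain feedback damps the modes below a level $\lambda$, the other modes are left to the natural dissipation, and a weighted Lyapunov functional combines the two effects. This gives a decay rate of order $\lambda$ with an overshoot $e^{C\sqrt\lambda}$. Since $\sqrt\lambda\ll\lambda$, increasing rates on dyadic time intervals bring the state to zero in finite time, as in Coron--Nguyen \cite{CN} and Lebeau--Robbiano \cite{LR}. The nonlinear results of \cite{X2} are local, because the nonlinearity is exposed to the overshoot. We adapt the scheme so that the large overshoot stays away from the boundary.
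\begin{itemize}
\item The splitting is made in space. The feedback damps the state outside a boundary layer of width about $\lambda^{-1/2}$. Inside the layer, diffusion supplies the rate $\lambda$ whatever the boundary law. The Lyapunov functional is a weighted supremum norm.
\item This feedback acts on an auxiliary state $r$, and is converted into a control supported in $\omega$ by adding a corrector $w$. The corrector may be very large inside $\Omega$. On $\partial\Omega$ it vanishes and has a very small flux, because the Carleman weight is much larger there than on the support of the feedback.
\item The trace of $y=r+w$ is therefore at most a fixed multiple of the initial state, and the behavior of $f$ at infinity plays no role.
\end{itemize}
Several tools are borrowed. The weighted construction of controls is due to Fursikov--Imanuvilov \cite{FI}, and the bootstrap to bounded controls is in the spirit of \cite{Ba}. The interior nonlinearity is absorbed by a large Carleman parameter as in \cite{ELM}. Introducing a force and removing it afterwards is the fictitious control method, see for instance \cite{CL}. The constancy of the Carleman weight on the boundary has been used to handle boundary terms in linear problems, for example in \cite{CG,IPY}.\\

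We obtain three theorems, proved in Sections \ref{sec-rap}, \ref{sec-null} and \ref{sec-glob} respectively. The third is the main result.

\begin{theorem}[Quantitative rapid stabilization with bounded trace]\label{T1}
There is $C=C(\Omega,\omega)$ with the following property. Let $F=0$, let $f$ be locally Lipschitz with $f(0)=0$, and let $y_0\in L^\infty(\Omega)$. For every sufficiently large $\lambda$ there is a control for which the solution of \eqref{sys} exists for all $t\geq0$ and satisfies
\begin{align*}
|y|+|u|&\leq e^{C\sqrt\lambda\log\lambda}\,e^{-\lambda t}\,\|y_0\|_\infty&&\text{a.e. in }(0,\infty)\times\Omega,\\
|y|&\leq32\,\|y_0\|_\infty&&\text{a.e. on }(0,\infty)\times\partial\Omega .
\end{align*}
\end{theorem}

Next, let $j:\partial\Omega\times\R\to[0,+\infty]$ be a Borel function that is convex and lower semicontinuous in its second variable. Define on $L^2(\Omega)$
\[
J(v):=\frac12\int_\Omega|\nabla v|^2+\int_{\partial\Omega}j(x,v)\ \text{ if }v\in H^1(\Omega),\qquad J(v):=+\infty\ \text{ otherwise},
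\]
and assume $J\not\equiv+\infty$. The heat equation with the boundary law $-\partial_\nu y\in\partial_sj(x,y)$ is the evolution
\begin{equation}\label{sysJ}
y_t+\partial J(y)\ni1_\omega u,\qquad y(0)=y_0 .
\end{equation}
The domain of $J$ contains a translate of $H^1_0(\Omega)$, hence is dense in $L^2(\Omega)$. So \eqref{sysJ} has a unique solution $\mathcal S(y_0,u)\in C([0,T];L^2(\Omega))$ for all $y_0\in L^2(\Omega)$ and $u\in L^2(Q_T)$, see \cite{Br}. This setting contains the radiation law, Signorini's condition
\[
y\geq0,\qquad\partial_\nu y\geq0,\qquad y\,\partial_\nu y=0,
\]
and mixed Dirichlet--Neumann conditions on any Borel partition of $\partial\Omega$.

\begin{theorem}[Monotone boundary laws with uniform cost estimates]\label{T2}
There is $C=C(\Omega,\omega)$ such that, for every $j$ as above, every $T\in(0,1]$ and all $y_0,\bar y_0\in L^2(\Omega)$, there is a control $u$ with $\mathcal S(y_0,u)(T)=\mathcal S(\bar y_0,0)(T)$ and
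\[
\|u\|_{L^\infty(Q_T)}\leq\exp\Big(\frac CT\log^2\frac2T\Big)\,\|y_0-\bar y_0\|_{L^2(\Omega)} .
\]
\end{theorem}

\begin{theorem}[Small-time global controllability to trajectories]\label{T3}
Let $F$ satisfy \eqref{hypF} and let $f$ be any locally Lipschitz function. For every $T>0$, every trajectory $\bar y$ on $[0,T]$ and every $y_0\in L^\infty(\Omega)$, there is $u\in L^\infty(Q_T)$ such that \eqref{sys} has a unique bounded solution on $[0,T]$, and this solution satisfies
\[
y(T)=\bar y(T),\qquad\|y-\bar y\|_{L^\infty(\Sigma_T)}\leq32\,\|y_0-\bar y(0)\|_\infty .
\]
\end{theorem}

Unlike those of \cite{X2}, our controls are open loop and come from a fixed point argument. The exponent in Theorem \ref{T2} exceeds the usual $C/T$ by a logarithmic factor, which we do not claim to be necessary.

\section{Preliminary}
\subsection{Functional framework}
The letters $C$ and $c$ denote positive constants that depend only on $(\Omega,\omega)$. We set $d(x):=\operatorname{dist}(x,\partial\Omega)$, and $\Pi_a$ is the projection of $\R$ onto $[-a,a]$. We use the energy space
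\[
W(a,b):=\{y\in L^2(a,b;H^1(\Omega)):\ y_t\in L^2(a,b;H^1(\Omega)')\}\subset C([a,b];L^2(\Omega))
\]
and the trace inequality
\begin{equation}\label{trace}
\|v\|_{L^2(\partial\Omega)}^2\leq C\|v\|_{L^2(\Omega)}\|v\|_{H^1(\Omega)} .
\end{equation}
In this section $0<\tau\leq1$, and $\|\cdot\|_p$ is the norm of $L^p(Q_\tau)$.

\medskip
\noindent(1) \textit{The Neumann problem.}

For $H\in L^2(Q_\tau)$ and $B\in L^2(\Sigma_\tau)$, we say that $z\in W(0,\tau)$ solves
\begin{equation}\label{neu}
z_t-\Delta z=H,\qquad\partial_\nu z=B
\end{equation}
if $\langle z_t,v\rangle+\int_\Omega\nabla z\cdot\nabla v=\int_\Omega Hv+\int_{\partial\Omega}Bv$ for a.e. $t$ and all $v\in H^1(\Omega)$. For each $z(0)\in L^2(\Omega)$ there is a unique solution, and it depends continuously on the data. The energy identity gives
\begin{equation}\label{neu-est}
\|z\|_{L^2(0,\tau;H^1)}\leq2\sqrt\tau\,\|H\|_2\qquad\text{if }z(0)=0\text{ and }B=0 .
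\end{equation}

For fixed $z(0)$, weak convergence of $(H,B)$ implies strong convergence of $z$ in $L^2(0,\tau;H^1)$. To see this, let $z_i(0)=0$ and $(H_i,B_i)\rightharpoonup0$. Then $z_i\rightharpoonup0$ in $W(0,\tau)$, so $z_i\to0$ in $L^2(Q_\tau)$ by the Aubin--Lions lemma and in $L^2(\Sigma_\tau)$ by \eqref{trace}. The energy identity now gives $\|\nabla z_i\|_2\to0$.

\medskip
\noindent(2) \textit{Nonlinear terms.}

In order to treat differences of solutions, we consider the more general system
\begin{equation}\label{gen}
\begin{cases}
y_t-\Delta y+G(t,x,y,\nabla y)=1_\omega u&\text{in }Q_T,\\
\partial_\nu y+g(t,x,y)=0&\text{on }\Sigma_T,\\
y(0)=y_0&\text{in }\Omega.
\end{cases}
\end{equation}
Here $G$ and $g$ are measurable in $(t,x)$ and continuous in the other variables. We omit $(t,x)$ from the notation. A \emph{bounded solution} is a function $y\in W(0,T)\cap L^\infty(Q_T)$ that solves the system in the sense of \eqref{neu}. Its trace and all the states $y(t)$ are then bounded by $\|y\|_{L^\infty(Q_T)}$. Bounded solutions of \eqref{sys} are unique when $f$ is locally Lipschitz, by the energy identity, \eqref{hypF}, \eqref{trace} and Gronwall's lemma.

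\begin{defi}\label{adm}
Let $M>0$ and $L,A\geq1$. The pair $(G,g)$ is \emph{$(M,L,A)$-admissible} if $g$ is bounded on $\Sigma_T\times[-M,M]$ and if, for a.e. $(t,x)$, all $|s|\leq M$, all $s'\in\R$ and all $p,p'\in\R^n$,
\begin{gather}
|G(s,p)|\leq L(|s|+|p|),\qquad s\,g(s)\geq-Ls^2,\label{H1}\\
|G(s+s',p+p')-G(s,p)|\leq A|s'|+L|p'|.\label{H2}
\end{gather}
\end{defi}

These conditions imply $G(0,0)=0$ and $g(0)=0$. Nothing is required of $g(s)$ for $|s|>M$, and the bound on $|g|$ will not enter the final estimates.

\medskip
\noindent(3) \textit{The Dirichlet problem.}

Let $\calX:=H^1(0,\tau;L^2(\Omega))\cap L^2(0,\tau;H^2\cap H^1_0(\Omega))$. By the Aubin--Lions lemma and \eqref{trace}, the map $w\mapsto(w,\partial_\nu w)$ is compact from $\calX$ to $L^2(0,\tau;H^1)\times L^2(\Sigma_\tau)$.

We also need the following consequence of maximal regularity and the parabolic Sobolev embedding \cite[Ch.~IV, Theorem 9.1 and Ch.~II, Lemma 3.3]{LSU}. Let $2\leq p<\infty$ and $p\leq q\leq\infty$ with $\frac1p-\frac1q<\frac1{n+2}$. If $z\in L^2(0,\tau;H^1_0)$ vanishes near $t=0$ and $t=\tau$, then, for either sign,
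\begin{equation}\label{LpLq}
\|z\|_q+\|\nabla z\|_q\leq C(\Omega,p,q)\,\|z_t\pm\Delta z\|_p .
\end{equation}
The constant does not depend on $\tau\leq 1$, as one sees by extending $z$ by zero.

\medskip
\noindent(4) \textit{Carleman estimates.}

For a parameter $k>0$ and the function $\psi$ given below, put
\begin{equation}\label{weights}
\kappa(t):=\frac{k\tau^2}{4t(\tau-t)}\geq k,\qquad\rho(t,x):=e^{\kappa(t)\psi(x)-k},\qquad P^*:=-\partial_t-\Delta .
\end{equation}

\begin{proposition}[Fursikov--Imanuvilov]\label{carl}
There are $\psi\in C^2(\overline\Omega)$, $c_0>0$ and $C_1\geq1$, depending only on $(\Omega,\omega)$, such that
\begin{equation}\label{psi}
\psi=1\text{ on }\partial\Omega,\qquad\tfrac12\leq\psi\leq1-c_0d\ \text{ in }\Omega,
\end{equation}
and such that, for all $\tau\in(0,1]$, $k\geq C_1/\tau$ and $\varphi\in\calX$,
\[
\iint_{Q_\tau}\rho^{-2}\big(\kappa^3\varphi^2+\kappa|\nabla\varphi|^2\big)\leq C_1\iint_{Q_\tau}\rho^{-2}\big(|P^*\varphi|^2+1_\omega\kappa^3\varphi^2\big).
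\]
\end{proposition}

\begin{proof}
This is the classical estimate of \cite{FI}, see also \cite[Lemma 1.3]{FG}, in another normalization. That estimate holds for $s\geq s_0(\tau+\tau^2)$ with the weight $e^{-2s\alpha}$, where
\[
\alpha=\frac{E^2-e^{\beta\eta(x)}}{t(\tau-t)},\qquad E=e^{\beta\max\eta}.
\]
Here $\beta$ is a fixed large number, and $\eta\in C^2(\overline\Omega)$ is positive in $\Omega$, with $\eta=0$ and $\nabla\eta\neq0$ on $\partial\Omega$. Take $\psi=(E^2-e^{\beta\eta})/(E^2-1)$ and $k=4s(E^2-1)/\tau^2$, so that $s\alpha=\kappa\psi$. Then $\psi\geq E/(E+1)\geq\frac12$ and $1-\psi\geq c\eta\geq c_0d$.
\end{proof}

For $k\geq C_1/\tau$, direct computation gives
\begin{equation}\label{der}
\begin{gathered}
|\kappa'|\leq\frac{4\kappa^2}{k\tau}\leq4\kappa^2,\qquad|\nabla\rho^{\pm1}|\leq C\kappa\rho^{\pm1},\\
|\partial_t\rho^{\pm1}|+|\Delta\rho^{\pm1}|\leq C\kappa^2\rho^{\pm1}.
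\end{gathered}
\end{equation}
Every function $\kappa^a\rho^{-1}$, $a\geq0$, is bounded, because $\psi\geq\frac12$. Finally, since $4\kappa(t)\geq1/\min(t,\tau-t)$, we may fix a sequence of cutoff functions
\begin{equation}\label{zeta}
\zeta\in C_c^\infty((0,\tau);[0,1]),\qquad|\zeta'|\leq C\kappa,\qquad\zeta\to1\text{ pointwise}.
\end{equation}

\subsection{Open loop controls in weighted spaces}
Let $\calE$ be the Hilbert space with norm $\|h\|_\calE:=\|\kappa^{-3/2}\rho h\|_2$. It embeds in $L^2(Q_\tau)$. Set $N:=3n+9$.

\begin{proposition}[The corrector]\label{corr}
There is $C_2=C_2(\Omega,\omega)\geq1$ with the following property. For $\tau\in(0,1]$ and $k\geq C_1/\tau$, there is a bounded linear map $h\mapsto(w,u)$ from $\calE$ to $\calX\times L^2(Q_\tau)$ such that
\begin{gather}
w_t-\Delta w=h+1_\omega u,\qquad w(0)=w(\tau)=0,\label{w-eq}\\
\|\rho w\|_2+\|\kappa^{-1}\rho\nabla w\|_2\leq C_2\|h\|_\calE .\label{w-L2}
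\end{gather}
If in addition $\rho|h|\leq S+\rho(\kappa^2|w|+\kappa|\nabla w|)$ a.e., for some number $S\geq0$, then
\begin{equation}\label{w-Linf}
|w|+|\nabla w|+|u|\leq C_2\,(S+\|h\|_\calE)\,\kappa^N\rho^{-1}\qquad\text{a.e. in }Q_\tau .
\end{equation}
\end{proposition}

\begin{proof}
\textit{Construction.} By Proposition \ref{carl},
\[
\mathfrak a(\varphi,\phi):=\iint_{Q_\tau}\rho^{-2}\big(P^*\varphi\,P^*\phi+1_\omega\kappa^3\varphi\phi\big)
\]
is a scalar product on $\calX$, the completion of $\calX$ embeds in $L^2_{loc}(0,\tau;H^1_0)$, and $|\iint h\phi|\leq C\|h\|_\calE\,\mathfrak a(\phi,\phi)^{1/2}$. Let $\varphi$ be the element of the completion such that $\mathfrak a(\varphi,\phi)=\iint h\phi$ for all $\phi\in\calX$. Set
\[
w:=\rho^{-2}P^*\varphi,\qquad u:=-1_\omega\rho^{-2}\kappa^3\varphi .
\]
Since $\mathfrak a(\varphi,\varphi)\leq C\|h\|_\calE^2$, we have
\begin{equation}\label{LM}
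\|\rho w\|_2+\|u\|_\calE+\|\rho^{-1}\varphi\|_2+\|\rho^{-1}\nabla\varphi\|_2\leq C\|h\|_\calE .
\end{equation}
Let $\tilde w\in\calX$ solve $\tilde w_t-\Delta\tilde w=h+u$ with $\tilde w(0)=0$. The definition of $\varphi$ and an integration by parts give
\[
\iint_{Q_\tau}(w-\tilde w)P^*\phi=\int_\Omega\tilde w(\tau)\phi(\tau),\qquad\forall\,\phi\in\calX .
\]
As $\phi$ ranges over the functions with $\phi(\tau)=0$, $P^*\phi$ ranges over $L^2(Q_\tau)$. Hence $w=\tilde w$, and then $w(\tau)=0$. This proves \eqref{w-eq} and the boundedness of the map.

\textit{Proof of \eqref{w-L2}.} Multiply \eqref{w-eq} by $\zeta^2\kappa^{-2}\rho^2w$ and integrate. By \eqref{der} and \eqref{zeta},
\[
\|\zeta\kappa^{-1}\rho\nabla w\|_2^2\leq C\|\rho w\|_2\big(\|\rho w\|_2+\|\zeta\kappa^{-1}\rho\nabla w\|_2+\|h+u\|_\calE\big).
\]
We conclude by Young's inequality, \eqref{LM} and Fatou's lemma.

\textit{Proof of \eqref{w-Linf}.} For $0\leq i\leq n+2$, define $\frac1{p_i}:=\frac12\big(1-\frac i{n+2}\big)$ and
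\[
Z_i:=\kappa^{-3i}\Big(\kappa^{-1}\rho\,(|w|+|\nabla w|)+\rho^{-1}(|\varphi|+|\nabla\varphi|)\Big).
\]
By \eqref{w-L2} and \eqref{LM}, $\|Z_0\|_{p_0}\leq C\|h\|_\calE$. For $i\leq n+1$, consider
\[
z_1:=\zeta\kappa^{-3i-3}\rho w,\qquad z_2:=\zeta\kappa^{-3i-2}\rho^{-1}\varphi .
\]
We use \eqref{der}, \eqref{zeta}, the assumption on $h$, and the relations $\rho|u|\leq\kappa^3\rho^{-1}|\varphi|$ and $P^*\varphi=\rho^2w$. They yield
\begin{align*}
|(\partial_t-\Delta)z_1|&\leq\kappa^{-3i-3}\Big(S+C\rho(\kappa^2|w|+\kappa|\nabla w|)+\kappa^3\rho^{-1}|\varphi|\Big)\leq S+CZ_i,\\
|P^*z_2|&\leq\kappa^{-3i-2}\Big(\rho|w|+C\rho^{-1}(\kappa^2|\varphi|+\kappa|\nabla\varphi|)\Big)\leq CZ_i .
\end{align*}
On the other hand, \eqref{der} gives
\[
\zeta Z_{i+1}\leq C\big(|z_1|+|\nabla z_1|+|z_2|+|\nabla z_2|\big).
\]
By \eqref{LpLq} and the limit $\zeta\to1$, we obtain $\|Z_{i+1}\|_{p_{i+1}}\leq C(S+\|Z_i\|_{p_i})$. After $n+2$ steps, $\|Z_{n+2}\|_\infty\leq C(S+\|h\|_\calE)$. It remains to note that $\rho(|w|+|\nabla w|+|u|)\leq\kappa^3Z_0=\kappa^NZ_{n+2}$.
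\end{proof}

\subsection{Lyapunov functionals}
Fix a smooth function $\Theta:[0,\infty)\to[1,2]$ such that $\Theta(\xi)=2-\frac\xi4-\frac{\xi^2}4$ on $[0,1]$ and $\Theta=1$ on $[2,\infty)$. For $\delta>0$, define
\[
\phi_\delta(x):=\Theta\big(d(x)/\delta\big),\qquad V_\delta(r):=\|r/\phi_\delta\|_{L^\infty(\Omega)} .
\]
Then
\begin{equation}\label{equiv}
V_\delta(r)\leq\|r\|_\infty\leq2V_\delta(r).
\end{equation}
The next lemma replaces the dissipation of high frequencies used in \cite{X2}. Put $C_3:=\|\Theta''\|_\infty+1$.

\begin{lemma}\label{lem-phi}
There is $\delta_0=\delta_0(\Omega)\in(0,\frac1{12}]$ such that, for $L\geq1$ and $0<\delta\leq\delta_0/L$, we have $\phi_\delta\in C^2(\overline\Omega)$ and
\begin{align*}
-\Delta\phi_\delta-L(\phi_\delta+|\nabla\phi_\delta|)&\geq\delta^{-2}\big(\tfrac18-C_31_{\{d>\delta\}}\big)\phi_\delta&&\text{in }\Omega,\\
\partial_\nu\phi_\delta&\geq L\phi_\delta+1&&\text{on }\partial\Omega .
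\end{align*}
\end{lemma}

\begin{proof}
For small $\delta_0$, the function $d$ is $C^2$ on $\{d\leq3\delta_0\}$, with $|\nabla d|=1$ and $|\Delta d|\leq C$. Decreasing $\delta_0$ if necessary, we get
\[
-\Delta\phi_\delta-L(\phi_\delta+|\nabla\phi_\delta|)\geq\delta^{-2}\big(-\Theta''(d/\delta)-CL\delta\big)\geq\delta^{-2}\big(-\Theta''(d/\delta)-\tfrac14\big).
\]
The last bracket equals $\frac14$ where $d\leq\delta$, and it is at least $\frac34-C_3$ elsewhere. Since $1\leq\phi_\delta\leq2$, the first inequality follows. On the boundary, $\partial_\nu\phi_\delta=\frac1{4\delta}\geq3L\geq L\phi_\delta+1$.
\end{proof}

\begin{proposition}[Lyapunov estimates]\label{lyap}
Let $L\geq1$ and $0<\delta\leq\delta_0/L$. Let $\chi\in L^\infty((a,b)\times\Omega)$ and a positive function $\mu\in C^1([a,b])$ satisfy
\begin{equation}\label{ly1}
\frac{\mu'}\mu+\frac1{8\delta^2}+\chi\geq\frac{C_3}{\delta^2}1_{\{d>\delta\}} .
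\end{equation}
Put $\Phi:=\mu\phi_\delta$. Let $r\in W(a,b)$ solve \eqref{neu}, and assume that a.e. where $|r|>\Phi$, in the interior and on the boundary respectively,
\begin{equation}\label{ly2}
H\sgn r\leq L(|r|+|\nabla r|)-\chi\Phi,\qquad B\sgn r\leq L|r|+\mu .
\end{equation}
If $V_\delta(r(a))\leq\mu(a)$, then $V_\delta(r(t))\leq\mu(t)$ for all $t\in[a,b]$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-phi} and \eqref{ly1},
\[
\Phi_t-\Delta\Phi\geq L(\Phi+|\nabla\Phi|)-\chi\Phi,\qquad\partial_\nu\Phi\geq L\Phi+\mu .
\]
Test the equation for $r-\Phi$ with $v:=(r-\Phi)^+$. By \eqref{ly2},
\[
\frac12\frac d{dt}\int_\Omega v^2+\int_\Omega|\nabla v|^2\leq L\int_\Omega(v+|\nabla v|)v+L\int_{\partial\Omega}v^2 .
\]
Since $v(a)=0$, inequality \eqref{trace} and Gronwall's lemma give $v=0$. The same argument applies to $-r$.
\end{proof}

\subsection{On the choice of constants}\label{sec-const}
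\mbox{}

$\bullet$ We set $\tau_*:=\delta_0^2/(2C_3)$, so that $\tau_*<2^{-8}$, and $C_4:=C_2(1+2|\Omega|^{1/2})$.

$\bullet$ To $\tau$ and $k$ we associate a decay rate, a layer width and a gain:
\begin{equation}\label{par}
\Lambda:=\frac{100k}\tau,\qquad\eps:=(8\Lambda)^{-1/2},\qquad\gamma:=C_3\eps^{-2}.
\end{equation}

$\bullet$ We fix $C_*=C_*(\Omega,\omega)\geq1$ so large that, for all $L,A\geq1$, the conditions
\begin{equation}\label{cond}
0<\tau\leq\frac{\tau_*}{L^2},\qquad k\geq C_*\Big(A^{2/3}+\frac{\log^2\tau}\tau\Big)
\end{equation}
imply
\begin{gather}
k\geq\max(C_1/\tau,\,2N),\qquad2C_2A\leq k^{3/2},\qquad2C_2L\leq k^{1/2},\label{c1}\\
32\,C_4\,\gamma\,(5k)^Ne^{-c_0k\eps}\leq1 .\label{c2}
\end{gather}
For \eqref{c1} this is possible because $\log^2\tau\geq1$ and $1/\tau\geq L^2$. For \eqref{c2}, put $X:=k\tau$, so that $X\geq C_*\log^2\tau\geq C_*$. Then
\[
\gamma\leq800\,C_3k^2,\qquad k\eps=\sqrt{X/800},\qquad k=X/\tau\leq Xe^{\sqrt{X/C_*}} .
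\]
The left side of \eqref{c2} is thus at most $CX^{N+2}\exp\big((N+2)\sqrt{X/C_*}-c\sqrt X\big)$. If $C_*$ is large, this is less than $1$ for all $X\geq C_*$.

\section{Quantitative rapid stabilization}\label{sec-rap}
The following statement on a single time interval is the core of the paper. The size $A$ of the interior nonlinearity restricts $k$, but it affects neither the admissible times nor the bound on the trace.

\begin{theorem}[Decay on one interval]\label{stage}
Let $(G,g)$ be $(M,L,A)$-admissible on $(0,\tau)$, let $(\tau,k)$ satisfy \eqref{cond}, and let $m:=\|y_0\|_\infty\leq M/32$. There are a control $u$ and a bounded solution $y$ of \eqref{gen} on $[0,\tau]$ such that
\[
\|y(\tau)\|_\infty\leq e^{-3k}m,\qquad|y|+|u|\leq e^km\ \text{ in }Q_\tau,\qquad|y|\leq32m\ \text{ on }\Sigma_\tau .
\]
\end{theorem}

\begin{proof}
If $m=0$ we take $y=u=0$, so let $m>0$. Let $t_1:=\tau/2$, so that $\kappa(t_1)=k$, and define $t_2\in(t_1,\tau)$ by $\kappa(t_2)=5k$. The feedback coefficient and the expected decay profile are
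\[
\chi(t,x):=\gamma\,1_{(t_1,t_2)}(t)\,1_{\{d>\eps\}}(x),\qquad
\sigma(t):=\begin{cases}1,&t\in[0,t_1],\\e^{k-\kappa(t)},&t\in[t_1,t_2],\\e^{-4k},&t\in[t_2,\tau].\end{cases}
\]
We look for $y=r+w$, where $r$ solves the damped system
\begin{equation}\label{r-sys}
r_t-\Delta r+G(r,\nabla r)=-\chi r,\qquad\partial_\nu r+g(r)=-\partial_\nu w,\qquad r(0)=y_0,
\end{equation}
and $(w,u)$ is given by Proposition \ref{corr} with the source
\begin{equation}\label{h-sys}
h=\chi r+G(r,\nabla r)-G(r+w,\nabla r+\nabla w).
\end{equation}
There are four steps.
\begin{itemize}
\item[\textit{Step 1.}] We solve a truncated version of \eqref{r-sys}--\eqref{h-sys}.
\item[\textit{Step 2.}] The Lyapunov estimates give $|r|\leq32m\sigma$.
\item[\textit{Step 3.}] The weighted estimates give $|\partial_\nu w|\leq m\sigma$.
\item[\textit{Step 4.}] The truncations are therefore inactive, and $y=r+w$ is the desired solution.
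\end{itemize}

\medskip
\noindent\textit{Step 1.} For any function $r$, write $\tilde r:=\Pi_{32m\sigma(t)}r$, so that $|\tilde r|\leq M$. Where $\chi\neq0$, \eqref{psi} gives $\rho\sigma=e^{-\kappa(1-\psi)}\leq e^{-c_0k\eps}$. Therefore
\begin{equation}\label{S}
\rho\,\chi\,|\tilde r|\leq S:=32\,m\,\gamma\,e^{-c_0k\eps}.
\end{equation}
For a number $R$ chosen below, let $\calK$ be the set of pairs $(r,w)\in L^2(0,\tau;H^1)^2$ with
\[
\|r\|_{L^2(0,\tau;H^1)}\leq R,\qquad\|\rho w\|_2+\|\kappa^{-1}\rho\nabla w\|_2\leq2C_2|\Omega|^{1/2}S .
\]
This set is nonempty, convex and closed. For $(r,w)\in\calK$, put
\[
h:=\chi\tilde r+G(\tilde r,\nabla r)-G(\tilde r+w,\nabla r+\nabla w).
\]
By \eqref{H2} and \eqref{S},
\begin{equation}\label{h-pt}
\rho|h|\leq S+\rho\,(A|w|+L|\nabla w|).
\end{equation}
Together with \eqref{c1}, this gives
\begin{equation}\label{h-E}
\|h\|_\calE\leq|\Omega|^{1/2}S+Ak^{-3/2}\|\rho w\|_2+Lk^{-1/2}\|\kappa^{-1}\rho\nabla w\|_2\leq2|\Omega|^{1/2}S .
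\end{equation}
Let $(\hat w,u)$ be the image of $h$ under the map of Proposition \ref{corr}. Let $\hat r$ solve the linear Neumann problem
\begin{equation}\label{r-hat}
\begin{cases}
\hat r_t-\Delta\hat r=-G(\tilde r,\nabla r)-\chi\tilde r&\text{in }Q_\tau,\\
\partial_\nu\hat r=-g(\tilde r)-\Pi_{m\sigma(t)}(\partial_\nu\hat w)&\text{on }\Sigma_\tau,\\
\hat r(0)=y_0&\text{in }\Omega.
\end{cases}
\end{equation}
We check the hypotheses of Schauder's theorem for $(r,w)\mapsto(\hat r,\hat w)$.

The set $\calK$ is invariant for a suitable $R$. Indeed, \eqref{w-L2} and \eqref{h-E} give the required bound on $\hat w$. In \eqref{r-hat}, the boundary datum is bounded independently of $(r,w)$, and the source is bounded by $(L+\gamma)M+L|\nabla r|$. By \eqref{neu-est} and $L^2\tau\leq\tau_*$,
\[
\|\hat r\|_{L^2(0,\tau;H^1)}\leq R_0+2\sqrt\tau LR\leq R_0+R/2,
\]
where $R_0$ does not depend on $R$ or on $(r,w)$. We take $R:=2R_0$.

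The image of $\calK$ is relatively compact, because $\hat w$ stays bounded in $\calX$ and the data of \eqref{r-hat} stay bounded in $L^2$.

The map is continuous. If $(r_i,w_i)\to(r,w)$ in $\calK$, then $h_i\to h$ in measure, hence weakly in $\calE$ by \eqref{h-E}. So $\hat w_i\rightharpoonup\hat w$ in $\calX$, which gives $\hat w_i\to\hat w$ in $L^2(0,\tau;H^1)$ and $\partial_\nu\hat w_i\to\partial_\nu\hat w$ in $L^2(\Sigma_\tau)$. The data of \eqref{r-hat} then converge in measure and are bounded in $L^2$, so they converge weakly. Thus $\hat r_i\to\hat r$ in $L^2(0,\tau;H^1)$.

From now on $(r,w)\in W(0,\tau)\times\calX$ is a fixed point, and $u$ is the associated control.

\medskip
\noindent\textit{Step 2.} Let $H$ and $B$ be the right-hand sides in \eqref{r-hat}. We first note that \eqref{ly2} holds whenever
\begin{equation}\label{range}
m\sigma\leq\mu\leq16\,m\sigma .
\end{equation}
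Indeed, in that case $\Phi\leq32m\sigma$. Where $|r|>\Phi$, the function $\tilde r$ has the sign of $r$ and $\Phi\leq|\tilde r|\leq|r|$. So \eqref{H1} gives
\[
H\sgn r\leq L(|r|+|\nabla r|)-\chi\Phi,\qquad B\sgn r\leq L|\tilde r|+m\sigma\leq L|r|+\mu .
\]

Put $\delta:=\delta_0/L$ and $D:=C_3\delta^{-2}$. By \eqref{cond} we have $D\tau\leq\frac12$, hence $e^{D\tau}\leq2$, and $\eps\leq\sqrt\tau\leq\delta$. We apply Proposition \ref{lyap} three times, together with \eqref{equiv}. Each of the three functions $\mu$ below satisfies \eqref{range}.
\begin{itemize}
\item On $[0,t_1]$ we use $V_\delta$ and $\mu=me^{Dt}$. Condition \eqref{ly1} holds because $\mu'/\mu=D$. We get $\|r(t)\|_\infty\leq4m$.
\item On $[t_1,t_2]$ we use $V_\eps$ and $\mu=4m\sigma$. By \eqref{der} and $\kappa\leq5k$, we have $\mu'/\mu=-\kappa'\geq-\Lambda=-\frac1{8\eps^2}$. Since $\chi=C_3\eps^{-2}1_{\{d>\eps\}}$, condition \eqref{ly1} holds. We get $\|r(t)\|_\infty\leq8m\sigma(t)$.
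\item On $[t_2,\tau]$ we use $V_\delta$ and $\mu=8me^{-4k}e^{D(t-t_2)}$. We get $\|r(t)\|_\infty\leq32me^{-4k}$.
\end{itemize}
Consequently
\begin{equation}\label{r-bound}
\|r(t)\|_\infty\leq32\,m\,\sigma(t),\qquad\forall\,t\in[0,\tau],
\end{equation}
and $\tilde r=r$ both in $Q_\tau$ and on $\Sigma_\tau$.

\medskip
\noindent\textit{Step 3.} By \eqref{c1}, $A\leq\kappa^2$ and $L\leq\kappa$. Hence \eqref{h-pt} allows us to use \eqref{w-Linf}. With \eqref{h-E}, \eqref{S} and \eqref{c2}, we obtain
\begin{equation}\label{w-bound}
|w|+|\nabla w|+|u|\leq C_4S\,\kappa^N\rho^{-1}\leq m\Big(\frac\kappa{5k}\Big)^Ne^{k-\kappa\psi}\qquad\text{a.e. in }Q_\tau.
\end{equation}
For a.e. $t$ we have $\nabla w(t)\in H^1(\Omega)^n$, so this inequality passes to the trace. Since $\psi=1$ on $\partial\Omega$,
\[
|\partial_\nu w|\leq m\Big(\frac\kappa{5k}\Big)^Ne^{k-\kappa}\leq m\sigma\qquad\text{on }\Sigma_\tau .
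\]
The last inequality is immediate on $[t_1,t_2]$. On $(0,t_1)$ and on $(t_2,\tau)$ it follows from $\kappa\geq k$ and $\kappa\geq5k$ respectively, because $\xi\mapsto\xi^Ne^{-\xi}$ decreases for $\xi\geq N$.

\medskip
\noindent\textit{Step 4.} By Steps 2 and 3, the pair $(r,w)$ solves \eqref{r-sys}--\eqref{h-sys}. Adding \eqref{r-sys} and \eqref{w-eq}, we see that $y:=r+w$ satisfies
\[
y_t-\Delta y+G(y,\nabla y)=1_\omega u,\qquad\partial_\nu y+g(r)=0,\qquad y(0)=y_0 .
\]
On $\Sigma_\tau$ we have $w=0$, hence $y=r$. So $y$ solves \eqref{gen}, and $|y|\leq32m$ on $\Sigma_\tau$.

Since $w(\tau)=0$ and $k\geq2N\geq24$, estimate \eqref{r-bound} gives
\[
\|y(\tau)\|_\infty\leq32e^{-4k}m\leq e^{-3k}m .
\]
Finally, $\psi\geq\frac12$ and $\xi\mapsto\xi^Ne^{-\xi/2}$ decreases for $\xi\geq2N$. So \eqref{w-bound} gives $|w|+|u|\leq e^{k/2}m$, and therefore $|y|+|u|\leq(32+e^{k/2})m\leq e^km$.
\end{proof}

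\begin{proof}[Proof of Theorem \ref{T1}]
We may assume $m:=\|y_0\|_\infty>0$. Let $L\geq1$ be a Lipschitz constant of $f$ on $[-32m,32m]$. The pair $(0,f)$ is $(32m,L,1)$-admissible. Take
\[
\tau:=\sqrt{2C_*}\,\frac{\log\lambda}{\sqrt\lambda},\qquad k:=\lambda\tau=\sqrt{2C_*\lambda}\,\log\lambda .
\]
For large $\lambda$ we have $1/\lambda\leq\tau\leq\tau_*/L^2$. Then $k\tau=2C_*\log^2\lambda\geq C_*(\tau+\log^2\tau)$, so \eqref{cond} holds. Apply Theorem \ref{stage} successively on the intervals $[i\tau,(i+1)\tau]$, $i\geq0$. We get $\|y(i\tau)\|_\infty\leq e^{-3ik}m$, the bound $32m$ on the boundary, and, on the $i$-th interval,
\[
|y|+|u|\leq e^{k-3ik}m\leq e^{2k}e^{-\lambda t}m .\qedhere
\]
\end{proof}

\section{Quantitative null controllability with cost estimates}\label{sec-null}
We now use Theorem \ref{stage} on shrinking intervals with growing rates, following the piecewise construction of \cite{CN,X2}.

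\begin{theorem}[Null controllability with bounded trace]\label{null}
Let $(G,g)$ be $(M,L,A)$-admissible on $(0,T)$, where $0<T\leq\tau_*/L^2$, and let $\|y_0\|_\infty\leq M/32$. There are a control $u$ and a bounded solution $y$ of \eqref{gen} on $[0,T]$ such that $y(T)=0$ and
\begin{align*}
|y|+|u|&\leq\exp\Big(C_*A^{2/3}+\frac{2C_*}T\log^2\frac2T\Big)\|y_0\|_\infty&&\text{in }Q_T,\\
|y|&\leq32\,\|y_0\|_\infty&&\text{on }\Sigma_T .
\end{align*}
\end{theorem}

\begin{proof}
For $i\geq0$, define
\begin{gather*}
T_i:=T(1-2^{-i}),\qquad\tau_i:=T_{i+1}-T_i=2^{-i-1}T,\\
k_0:=C_*\Big(A^{2/3}+\frac{\log^2\tau_0}{\tau_0}\Big),\qquad k_i:=3^ik_0 .
\end{gather*}
When $\tau\leq2^{-5}$, halving $\tau$ multiplies $\tau^{-1}\log^2\tau$ by at most $2(6/5)^2<3$. Hence every pair $(\tau_i,k_i)$ satisfies \eqref{cond}.

Apply Theorem \ref{stage} successively on $[T_i,T_{i+1}]$ with the parameter $k_i$. This is allowed because the numbers $m_i:=\|y(T_i)\|_\infty$ do not increase. In particular $|y|\leq32m_0$ on $\Sigma_T$. Moreover,
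\[
m_i\leq e^{-3(k_0+\dots+k_{i-1})}m_0=e^{-\frac32(k_i-k_0)}m_0,
\]
and therefore
\begin{equation}\label{tail}
|y|+|u|\leq e^{k_i}m_i\leq e^{k_0}e^{-\frac12(k_i-k_0)}m_0\qquad\text{in }(T_i,T_{i+1})\times\Omega .
\end{equation}
This proves the bound in $Q_T$.

It remains to check that $y$ is a solution up to time $T$. The functions $y$ and $u$ are bounded in $Q_T$, and $g(y)$ is bounded on $\Sigma_T$. By \eqref{H2}, $|G(y,\nabla y)|\leq A|y|+L|\nabla y|$. The energy identity on $[0,T_i]$ then bounds $\|\nabla y\|_{L^2(Q_{T_i})}$ independently of $i$. Hence $y\in L^2(0,T;H^1)$, and $y\in W(0,T)$ by the equation. Finally, \eqref{tail} gives $y(T)=0$.
\end{proof}

\begin{remark}
Theorem \ref{null} applies to the linear condition $\partial_\nu y+b(t,x)y=0$ with any bounded measurable $b\geq0$. For $G=0$ one can take $L=A=1$, so the cost does not depend on $b$. This should be compared with the factor $\exp(C\|b\|_\infty^2)$ of \cite{FGGP1}.
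\end{remark}

\begin{proof}[Proof of Theorem \ref{T2}]
We regularize the boundary law, control the regularized systems uniformly, and pass to the limit.

\medskip
\noindent\textit{Step 1. Regularization.} For integers $\ell\geq1$, let
\[
j_\ell(x,s):=\inf_{s'\in\R}\Big(j(x,s')+\frac\ell2|s-s'|^2\Big),\qquad f_\ell:=\partial_sj_\ell .
\]
The function $f_\ell$ is measurable in $x$, and it is nondecreasing and $\ell$-Lipschitz in $s$. Since $J\not\equiv+\infty$ and $f_\ell^2\leq2\ell j_\ell$, we have $j_\ell(\cdot,0)\in L^1(\partial\Omega)$ and $f_\ell(\cdot,0)\in L^2(\partial\Omega)$. Let $J_\ell$ and $\mathcal S_\ell$ be the corresponding functional and solution map. Then $\mathcal S_\ell(y_0,u)$ is the unique solution in $W(0,T)$ of
\[
y_t-\Delta y=1_\omega u,\qquad\partial_\nu y+f_\ell(x,y)=0,\qquad y(0)=y_0 .
\]

The convex lower semicontinuous functionals $J_\ell$ increase to $J$. This implies the strong convergence of the resolvents of $\partial J_\ell$ to those of $\partial J$ \cite[Chapter 3]{At}. By \cite[Theorem 3.16]{Br}, for fixed $y_0\in L^2(\Omega)$ and $u\in L^2(Q_T)$,
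\begin{equation}\label{mosco}
\mathcal S_\ell(y_0,u)\longrightarrow\mathcal S(y_0,u)\quad\text{in }C([0,T];L^2(\Omega)).
\end{equation}

\medskip
\noindent\textit{Step 2. Uniform controls.} Let $\bar y_\ell:=\mathcal S_\ell(\bar y_0,0)$ and $z_0:=y_0-\bar y_0$. A function $z$ equals $\mathcal S_\ell(y_0,u)-\bar y_\ell$ exactly when it solves \eqref{gen} with initial state $z_0$, with $G=0$, and with
\[
g(t,x,s):=f_\ell(x,\bar y_\ell(t,x)+s)-f_\ell(x,\bar y_\ell(t,x)).
\]
We have $s\,g(s)\geq0$ and $|g(s)|\leq\ell|s|$. So $(0,g)$ is $(M,1,1)$-admissible for every $M$.

Put $T':=\tau_*T$ and take $u=0$ on $(0,T')$. Let $v\geq0$ solve the heat equation with homogeneous Neumann condition and $v(0)=|z_0|$. Testing with $(\pm z-v)^+$ shows that $|z|\leq v$ on this interval. The $L^2$--$L^\infty$ bound for the Neumann semigroup then gives
\[
\|z(T')\|_\infty\leq CT^{-n/4}\|z_0\|_{L^2(\Omega)} .
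\]
On $(T',2T')$ we use Theorem \ref{null}, and afterwards we take $u=0$. We obtain controls $u_\ell$ such that
\[
\mathcal S_\ell(y_0,u_\ell)(T)=\bar y_\ell(T),\qquad\|u_\ell\|_{L^\infty(Q_T)}\leq\exp\Big(\frac CT\log^2\frac2T\Big)\|z_0\|_{L^2(\Omega)},
\]
where $C$ depends neither on $\ell$ nor on $j$.

\medskip
\noindent\textit{Step 3. Passage to the limit.} Along a subsequence, $u_\ell$ converges weakly-$*$ in $L^\infty(Q_T)$ to a control $u$ that obeys the same bound. Let $e_\ell:=\mathcal S_\ell(y_0,u_\ell)-\mathcal S_\ell(y_0,u)$. The monotonicity of $f_\ell$ gives
\[
\frac12\|e_\ell(t)\|_{L^2(\Omega)}^2+\iint_{Q_t}|\nabla e_\ell|^2\leq\iint_{Q_t}1_\omega(u_\ell-u)\,e_\ell .
\]
So $e_\ell$ is bounded in $L^2(0,T;H^1(\Omega))$. By the equation, $\partial_te_\ell$ is bounded in $L^2(0,T;H^{-1}(\Omega))$. The Aubin--Lions lemma shows that $(e_\ell)$ is relatively compact in $L^2(Q_T)$. The right side above, at $t=T$, therefore tends to zero, and $e_\ell(T)\to0$ in $L^2(\Omega)$. Using \eqref{mosco} twice, we conclude that
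\[
\mathcal S(y_0,u)(T)=\lim\mathcal S_\ell(y_0,u_\ell)(T)=\lim\bar y_\ell(T)=\mathcal S(\bar y_0,0)(T).\qedhere
\]
\end{proof}

\section{Small-time global controllability}\label{sec-glob}
The order of the choices matters here. The initial error fixes the range of the trace, that range fixes $L$, and $L$ fixes the duration of the control. The truncation level for $F$ is chosen last.

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume $m:=\|y_0-\bar y(0)\|_\infty>0$. Set $M:=32m$ and $K:=\|\bar y\|_{L^\infty(Q_T)}+M$. Choose $L\geq1$ such that, for $|s_1|,|s_2|\leq K$ and $p_1,p_2\in\R^n$,
\begin{align*}
|f(s_1)-f(s_2)|&\leq L|s_1-s_2|,\\
|F(s_1,p_1)-F(s_2,p_2)|&\leq L\big(|s_1-s_2|+|p_1-p_2|\big).
\end{align*}
Put $T':=\min(T,\tau_*/L^2)$.

\medskip
\noindent\textit{Step 1. The equation for the difference.} For $R\geq M$, define
\begin{align*}
g(t,x,s)&:=f(\bar y+s)-f(\bar y),\\
G_R(t,x,s,p)&:=F(\bar y+\Pi_Rs,\nabla\bar y+p)-F(\bar y,\nabla\bar y),\\
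A_R&:=1+\sup\Big\{\frac{|F(s+s',p)-F(s,p)|}{|s'|}:\ |s|\leq K,\ 0<|s'|\leq2R,\ p\in\R^n\Big\}.
\end{align*}
By \eqref{hypF}, $A_R$ is finite and $A_R=o(\log^{3/2}R)$ as $R\to\infty$.

The pair $(G_R,g)$ is $(M,L,A_R)$-admissible. The boundedness of $g$ and \eqref{H1} follow from the choice of $L$. For \eqref{H2}, let $|s|\leq M$. Then $|\Pi_R(s+s')-s|\leq\min(|s'|,2R)$, and hence
\begin{align*}
|G_R(s+s',p+p')-G_R(s,p+p')|&\leq A_R|s'|,\\
|G_R(s,p+p')-G_R(s,p)|&\leq L|p'| .
\end{align*}

\medskip
\noindent\textit{Step 2. Removal of the truncation.} Apply Theorem \ref{null} on $[0,T']$ to $(G_R,g)$, with initial state $y_0-\bar y(0)$. It gives a bounded control $u$ and a solution $z$ such that $z(T')=0$, $|z|\leq32m$ on $\Sigma_{T'}$, and
\[
\|z\|_{L^\infty(Q_{T'})}\leq m\exp\Big(\frac{2C_*}{T'}\log^2\frac2{T'}\Big)\exp\big(C_*A_R^{2/3}\big).
\]
Only the last factor depends on $R$, and it is $R^{o(1)}$. For large $R$ the right side is thus at most $R$, so $\Pi_Rz=z$.

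Extend $z$ and $u$ by zero to $[T',T]$. Then $y:=\bar y+z$ is a bounded solution of \eqref{sys}, hence the only one. It satisfies $y(T)=\bar y(T)$ and the stated bound on $\Sigma_T$.
\end{proof}

Theorem \ref{T3} can also be used on short intervals when no trajectory exists on the whole of $[0,T]$. This shows that blow-up can always be prevented, and it removes the global Lipschitz assumption from the approximate controllability result of \cite{DFG}, for bounded initial states.

\begin{corollary}[Prevention of blow-up and approximate controllability]
Let $F$ satisfy \eqref{hypF} and let $f$ be locally Lipschitz. For all $T>0$, $y_0\in L^\infty(\Omega)$, $y_1\in L^2(\Omega)$ and $\theta>0$, there is $u\in L^\infty(Q_T)$ such that \eqref{sys} has a bounded solution on $[0,T]$ with $\|y(T)-y_1\|_{L^2(\Omega)}\leq\theta$.
\end{corollary}

\begin{proof}
By density we may assume $y_1\in L^\infty(\Omega)$. We first recall why there is a trajectory starting from $y_1$ on a short interval. Let
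\[
m:=1+\|y_1\|_\infty+|F(0,0)|+|f(0)|,
\]
and replace $s$ by $\Pi_{4m}s$ in $F(s,p)$ and $f(s)$. The new nonlinearities are globally Lipschitz, with some constant $L_0$. So the uncontrolled problem has a solution $\bar y\in W(0,1)$ with $\bar y(0)=y_1$. Apply Proposition \ref{lyap} with $L=L_0+1$, $\delta=\delta_0/L$, $\chi=0$ and $\mu=me^{C_3t/\delta^2}$. It gives $|\bar y|\leq4m$ for $t\leq\tau_*/L^2$, so $\bar y$ is a trajectory of \eqref{sys} on that interval.

Now choose an integer $I$ so large that $T/I\leq\tau_*/L^2$ and $\|\bar y(T/I)-y_1\|_{L^2(\Omega)}\leq\theta$. Divide $[0,T]$ into $I$ equal intervals. On each of them apply Theorem \ref{T3}, with a time translate of $\bar y$ as the target. The resulting solution is bounded on $[0,T]$, and $y(T)=\bar y(T/I)$.
\end{proof}

\end{document}
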